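\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ot}{\otimes}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\bL}{\mathbf L}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Hypercontractivity and the logarithmic Sobolev inequality for products of quantum Markov semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We replace the completely bounded log-Sobolev inequality of Beigi and King, which is never satisfied, by a weaker one that still implies hypercontractivity of products. Every reversible semigroup with a spectral gap satisfies the new inequality, with a constant that is optimal in terms of the gap. In particular, the log-Sobolev constant of generalized depolarizing semigroups tensorizes exactly in every dimension. We also prove that the $q\to p$ norms of the depolarizing channel are multiplicative for $q\le2\le p$, and determine the entanglement cost of all isotropic states. Finally, we show that the log-Sobolev constant of a general reversible semigroup does not tensorize.
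\end{abstract}

\section{Introduction}

Hypercontractivity (HC) concerns the time a Markov semigroup needs to become a contraction from $L_q$ to $L_p$. Gross~\cite{Gross} showed that this time is governed by a logarithmic Sobolev (LS) inequality. Most classical applications rest on a second fact, called tensorization: the LS constant of a product is the worst of the constants of its factors. Olkiewicz and Zegarlinski~\cite{OZ} extended the first fact to quantum semigroups. This paper is about the second.

Beigi and King~\cite{BK} approached tensorization through the completely bounded (CB) norm. Their main theorem identifies CB hypercontractivity with a CB log-Sobolev inequality. Together with their Gross Lemma and tensorization theorem \cite[Theorems 4--6]{BK}, it shows that a product is hypercontractive when each factor satisfies this inequality. Bardet and Rouz\'e~\cite{BR} then proved that the inequality fails for every finite constant. It can be repaired by an additive defect, but the defects of the factors add up.

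Without the CB norm, exact tensorization has been proved for several classes of qubit semigroups \cite{King14,BDR,DGOYZ,BM}, using King's inequality for $2\times2$ block matrices~\cite{King03}. That inequality fails for larger arrays of blocks~\cite{Aud08}. In higher dimensions, Temme, Pastawski and Kastoryano~\cite{TPK} bounded the constant of a product in terms of the spectral gap. The best result we know is due to Dong, Gao, Ou, Yao and Zhou~\cite{DGOYZ}. For a class that includes the generalized depolarizing semigroups, they prove tensorization up to the factor $\frac32\ln2\approx1.04$, and they leave exact tensorization in dimension $d\ge3$ open. In the opposite direction, Beigi and King expected that tensorization fails in general, but had no example.

Here we prove the Beigi--King conclusion for products under a weaker hypothesis, which we call the stable LS inequality. It arises from the CB inequality by replacing the entropy of the reference system with an entanglement of formation. We show that it holds for every reversible semigroup with a gap, with the sharp constant of the corresponding classical problem. This settles exact tensorization for generalized depolarizing semigroups. We then show that the hypothesis cannot be weakened to the ordinary LS inequality, by constructing a semigroup whose tensor square has a strictly worse constant.

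Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:main} states the results. Section~\ref{sec:block} proves an inequality for $d\times d$ block matrices, which is our main tool. The theorems are proved in the remaining sections, and two elementary lemmas are proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

Hilbert spaces are finite dimensional, and $\bL(\cH)$ is the space of operators on $\cH$ with the inner product $\la X,Y\ra=\tr X^*Y$. Traces and Schatten norms $\|\cdot\|_p$ are unnormalized. For any operator $Y$ we put
\[
h(Y)=\|Y\|_2^2\ln\|Y\|_2^2-\tr |Y|^2\ln|Y|^2 .
\]
This function is homogeneous of degree two, and it is the von Neumann entropy of $Y^*Y$ when $\|Y\|_2=1$. Note that $h(Y)=h(|Y|)=h(|Y^*|)$.

\subsection{Reversible semigroups}

Let $\Phi_t=e^{-t\cL}$ be a semigroup of unital completely positive maps on $\bL(\cH_S)$, where $d=\dim\cH_S\ge2$, with an invariant state $\sigma>0$. Define
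\[
\cK(X)=\sigma^{1/4}\,\cL\big(\sigma^{-1/4}X\sigma^{-1/4}\big)\,\sigma^{1/4}.
\]
The maps $e^{-t\cK}$ are completely positive, and $\cK(\sigma^{1/2})=0$. The semigroup is \emph{reversible} if $\cK$ is self-adjoint. It is \emph{strongly reversible} if, in addition, $\cL$ is self-adjoint for the inner product $\tr\sigma X^*Y$. For $\sigma=I/d$, which is the setting of~\cite{BK}, we have $\cK=\cL$ and the two notions agree.

The \emph{generalized depolarizing semigroup} has $\cL(X)=X-\tr(\sigma X)I$ and is strongly reversible. Its operator $\cK$ is the projection
\[
\cK_\sigma(X)=X-\tr(\sigma^{1/2}X)\,\sigma^{1/2}.
\]
The \emph{spectral gap} of a reversible semigroup is the largest $\lambda$ with $\cK\ge\lambda\cK_\sigma$.

A reversible semigroup satisfies $\mathrm{LS}(c)$ if
\begin{equation}\label{eq:LS}
\Ent_\sigma(X):=-h(X)-\tr X^2\ln\sigma\ \le\ c\,\la X,\cK X\ra\qquad\text{for all }X\ge0 .
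\end{equation}
It satisfies $\mathrm{HC}(c)$ if $\|\Phi_t(X)\|_{p,\sigma}\le\|X\|_{q,\sigma}$ for all $X$ whenever
\[
1<q\le p<\infty,\qquad t\ge\frac c4\ln\frac{p-1}{q-1}.
\]
Here $\|X\|_{p,\sigma}=\|\sigma^{1/2p}X\sigma^{1/2p}\|_p$. The quantum form of Gross's theorem is as follows.

\begin{thm}[{\cite{OZ}, \cite[Corollary 17]{BDR}}]\label{thm:gross}
For a strongly reversible semigroup, $\mathrm{LS}(c)$ and $\mathrm{HC}(c)$ are equivalent.
\end{thm}

The next lemma is essentially \cite[Lemma 23]{BDR}. Its proof is recalled in Appendix~\ref{app:CS}.

\begin{lemma}\label{lem:CS}
Let $T$ be completely positive and let $\cK$ come from a reversible semigroup. For every $Y$,
\begin{align*}
2\,|\la Y,TY\ra|&\le\la|Y|,T|Y|\ra+\la|Y^*|,T|Y^*|\ra,\\
2\,\la Y,\cK Y\ra&\ge\la|Y|,\cK|Y|\ra+\la|Y^*|,\cK|Y^*|\ra .
\end{align*}
\end{lemma}

\subsection{Slices}

Let $X\in\bL(\cH_S\ot\cH_R)$. Let $(F_k)$ be a finite Parseval frame of $\bL(\cH_S)$, that is, $\sum_k|\la F_k,B\ra|^2=\|B\|_2^2$ for all $B$. The corresponding \emph{slices} of $X$ are the operators $X_k=\tr_S\big((F_k^*\ot I)X\big)$. For the frame of matrix units they are the blocks $X_{ij}$ of $X$. For every frame and every linear map $T$ on $\bL(\cH_R)$,
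\begin{equation}\label{eq:slices}
\begin{gathered}
\sum_kX_k^*X_k=\tr_SX^*X,\qquad \sum_kX_kX_k^*=\tr_SXX^*,\\
\sum_k\la X_k,TX_k\ra=\la X,(\id\ot T)X\ra .
\end{gathered}
\end{equation}
We define
\[
H_R(X)=\inf\sum_kh(X_k),
\]
with the infimum over all frames. If $X$ is regarded as a unit vector of a doubled system $SS'RR'$, then $H_R(X)$ is the entanglement of formation of its marginal on $RR'$.

\section{Main results}\label{sec:main}

\begin{defn}
A reversible semigroup on $\bL(\cH_S)$ satisfies the stable LS inequality $\mathrm{SLS}(c)$ if, for every $\cH_R$ and every $X\ge0$ on $\cH_S\ot\cH_R$,
\begin{equation}\label{eq:SLS}
-h(X)-\tr X^2(\ln\sigma\ot I)+H_R(X)\ \le\ c\,\la X,(\cK\ot\id)X\ra .
\end{equation}
\end{defn}

We write $\mathrm{CBLS}(c)$ for the same condition with $h\big((\tr_SX^2)^{1/2}\big)$ in place of $H_R(X)$. For $\sigma=I/d$ this is the CB log-Sobolev inequality of~\cite{BK} at $q=2$, with $c=4\alpha$. Our first theorem obtains their conclusion for products from the weaker condition.

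\begin{thm}\label{thm:criterion}
The following hold for reversible semigroups.
\begin{enumerate}
\item[{\rm(i)}] $\mathrm{CBLS}(c)$ implies $\mathrm{SLS}(c)$, and $\mathrm{SLS}(c)$ implies $\mathrm{LS}(c)$.
\item[{\rm(ii)}] If $\Phi^{(1)}_t,\dots,\Phi^{(k)}_t$ satisfy $\mathrm{SLS}(c)$ and $\Psi_t$ satisfies $\mathrm{LS}(c)$, then the product $\Phi^{(1)}_t\ot\dots\ot\Phi^{(k)}_t\ot\Psi_t$ satisfies $\mathrm{LS}(c)$. If the factors are strongly reversible, it satisfies $\mathrm{HC}(c)$.
\end{enumerate}
\end{thm}

Our central result is that this hypothesis, unlike the CB one, holds whenever there is a gap. For $0<\delta\le1/2$ let
\[
c(\delta)=\frac{\ln(1/\delta-1)}{1-2\delta},\qquad c(1/2)=2 .
\]

\begin{thm}\label{thm:gap}
Let $\Phi_t$ be reversible with spectral gap $\lambda>0$, and let $\delta$ be the least eigenvalue of $\sigma$. Then $\Phi_t$ satisfies $\mathrm{SLS}\big(c(\delta)/\lambda\big)$.
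\end{thm}

The constant is optimal for every $\sigma$ and $\lambda$. Indeed, $c(\delta)$ is already the best constant in~\eqref{eq:LS} for one copy of the generalized depolarizing semigroup \cite[Theorem 25]{BDR}.

\begin{cor}\label{cor:products}
A product of reversible semigroups with gaps $\lambda_i>0$ and least eigenvalues $\delta_i$ satisfies $\mathrm{LS}\big(\max_ic(\delta_i)/\lambda_i\big)$. For a generalized depolarizing semigroup $\Phi_t$ in any dimension, the following are equivalent:
\begin{enumerate}
\item[{\rm(a)}] $c\ge c(\delta)$;
\item[{\rm(b)}] $\Phi_t$ satisfies $\mathrm{SLS}(c)$;
\item[{\rm(c)}] $\Phi_t^{\ot n}$ satisfies $\mathrm{HC}(c)$ for every $n$;
\item[{\rm(d)}] $\Phi_t$ satisfies $\mathrm{HC}(c)$.
\end{enumerate}
\end{cor}

For the depolarizing channel $\Delta_r(X)=rX+(1-r)\tr(X)I/d$ we prove more. The ordinary norms have the multiplicativity for which the CB norm was used in~\cite{BK}.

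\begin{thm}\label{thm:norm}
Let $d\ge2$, $0\le r\le1$ and $1\le q\le2\le p\le\infty$. For every completely positive map $\Psi$,
\[
\|\Delta_r\ot\Psi\|_{q\to p}=\|\Delta_r\|_{q\to p}\,\|\Psi\|_{q\to p}.
\]
\end{thm}

The cases $d=2$ and $q=1$ are due to King \cite{King14,Kingdep}. Tensor powers with $q=2$ and integer $p$ are treated in~\cite{DGOYZ}.

One might hope that every reversible semigroup tensorizes. This is false, even for $\sigma=I/d$.

\begin{thm}\label{thm:counter}
There are $d$ and a reversible semigroup $\Phi_t$ on $\bL(\mathbb C^d)$, with $\sigma=I/d$, such that $\Phi_t$ satisfies $\mathrm{LS}(1)$ and $\mathrm{HC}(1)$, while $\Phi_t\ot\Phi_t$ satisfies neither.
\end{thm}

So neither implication in Theorem~\ref{thm:criterion}(i) can be reversed.

We close with an application. Let $\omega_F$ be the isotropic state on $\mathbb C^d\ot\mathbb C^d$ whose overlap with the maximally entangled state is $F$. Its entanglement of formation $E_{\rm f}$ was studied by Terhal and Vollbrecht~\cite{TV}. Its entanglement cost is $E_{\rm c}(\omega_F)=\lim_nE_{\rm f}(\omega_F^{\ot n})/n$, by~\cite{HHT}.

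\begin{cor}\label{cor:cost}
For all $d$, $F$ and $n$ we have $E_{\rm f}(\omega_F^{\ot n})=nE_{\rm f}(\omega_F)$. Hence $E_{\rm c}(\omega_F)=E_{\rm f}(\omega_F)$.
\end{cor}

The passage from tensorized LS inequalities to entanglement cost is due to Fang~\cite{Fang}, who proved the case $d=2$ and close bounds for $d\ge3$. See \cite{DSYAW} for general two-qubit states and \cite{AB} for the underlying convex duality.

Three questions are not settled here. We do not prove a converse to Theorem~\ref{thm:criterion}(ii). Theorem~\ref{thm:norm} does not cover exponents on the same side of $2$. Finally, the violation we prove in Theorem~\ref{thm:counter} is small, so it does not decide whether tensorization always holds up to a universal factor, as asked in~\cite{DGOYZ}.

\section{Analysis of block matrices}\label{sec:block}

Fix $W=\diag(w_1,\dots,w_d)$ with $w_i>0$ and $\sum_iw_i^2=1$, and let $\delta=\min_iw_i^2$. We also write $W$ for $W\ot I_R$. For $X\ge0$ on $\mathbb C^d\ot\cH_R$, let $N_p(X)$ be the real symmetric matrix with entries $n_{ij}=\|X_{ij}\|_p$.

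For $i\ne j$ we can write $X_{ij}=X_{ii}^{1/2}CX_{jj}^{1/2}$ with $\|C\|_\infty\le1$, and $\|C\|_\infty<1$ if $X>0$. Thus $n_{ij}^2\le n_{ii}n_{jj}$, and
\begin{equation}\label{eq:trace-HS}
\tr N_p(X)\ge\|N_p(X)\|_2,\qquad\text{strictly if }X>0 .
\end{equation}

To a real symmetric matrix $N$ we associate a random variable $\xi_N$. Its law is the spectral measure, in the unit vector $W$, of the self-adjoint map $Z\mapsto NZW^{-1}$. Thus
\[
\E\,\xi_N^m=\tr N^mW^{2-m},\qquad m=0,1,2,\dots
\]
For $0<b\le a$ and a smooth function $f$, let $P_{a,b}[f]$ be the polynomial of degree at most three that interpolates $f$ at the nodes $a,a,b,b$. Its cubic coefficient is $f'''(x)/6$ for some $x\in[b,a]$.

The next lemma is the main step. It shows that norm compression survives for $d\times d$ blocks if $x^p$ is replaced by a cubic interpolant on the scalar side. We use the variational formula for the resolvent, as in Kosaki~\cite{Kos}. Cubic majorants were used for classical LS inequalities by Frank and Ivanisvili~\cite{FI}.

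\begin{lemma}\label{lem:compress}
Let $1<p<2$, $X\ge0$, $N=N_p(X)$ and $0<b\le a$. Then
\[
\tr X^pW^{2-p}\ \ge\ \E\,P_{a,b}[x^p](\xi_N).
\]
\end{lemma}

\begin{proof}
Let $\dd\nu(s)=\pi^{-1}\sin\big((p-1)\pi\big)s^{p-2}\,\dd s$ on $(0,\infty)$, so that $x^p=\int\frac{x^2}{x+s}\dd\nu(s)$. The map $\mathcal M(Z)=XZW^{-1}$ is positive semidefinite, and $\mathcal M(W)=X$. Therefore
\[
\tr X^pW^{2-p}=\la W,\mathcal M^pW\ra=\int\la X,(\mathcal M+s)^{-1}X\ra\,\dd\nu(s).
\]
For Hermitian $Z$, completing the square gives
\begin{equation}\label{eq:var}
\la X,(\mathcal M+s)^{-1}X\ra\ \ge\ Q_s(X,Z):=2\tr XZ-s\tr Z^2-\tr ZXZW^{-1}.
\end{equation}
We first choose a test matrix for $N$, and then lift it to $X$.

\medskip\noindent\emph{Step 1: the scalar test matrix.} Put
\[
\beta(s)=\frac{s}{(a+s)(b+s)},\qquad \ell_s(x)=\frac{ab+sx}{(a+s)(b+s)} .
\]
A direct computation gives
\begin{equation}\label{eq:chord}
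\frac{x}{x+s}-\ell_s(x)=-\beta(s)\,\frac{(x-a)(x-b)}{x+s},
\end{equation}
and hence
\[
2x\ell_s(x)-(x+s)\ell_s(x)^2=\frac{x^2}{x+s}-\beta(s)^2\frac{(x-a)^2(x-b)^2}{x+s}.
\]
The left side is a cubic in $x$ with $\nu$-integrable coefficients. By the right side, its integral is $P_{a,b}[x^p]$. So the matrix $z^0(s)=\beta(s)N+\ell_s(0)W$ satisfies
\[
\int Q_s(N,z^0(s))\,\dd\nu(s)=\E\,P_{a,b}[x^p](\xi_N).
\]

Let $r_i=n_{ii}/w_i$, so that $z^0_{ii}(s)=w_i\ell_s(r_i)$. We modify the diagonal and set
\[
z_{ij}(s)=\beta(s)n_{ij}\quad(i\ne j),\qquad z_{ii}(s)=w_i\min\Big\{\ell_s(r_i),\frac{r_i}{r_i+s}\Big\}.
\]
The terms of $Q_s(N,z)$ that involve $\zeta=z_{ii}$ are
\[
2\zeta\Big(n_{ii}-\frac{\beta(s)}{w_i}\sum_{k\ne i}n_{ik}^2\Big)-(r_i+s)\zeta^2 .
\]
This expression decreases for $\zeta\ge w_ir_i/(r_i+s)$. Hence $Q_s(N,z(s))\ge Q_s(N,z^0(s))$.

By~\eqref{eq:chord}, $z_{ii}(s)/w_i$ equals $r_i/(r_i+s)$ if $r_i\notin[b,a]$. Otherwise it is a convex combination of $a/(a+s)$ and $b/(b+s)$, with weights independent of $s$. In both cases,
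\begin{equation}\label{eq:concave}
\rho\mapsto z_{ii}(s/\rho)\ \text{ is concave, nondecreasing and tends to $0$ as }\rho\to0 .
\end{equation}

\medskip\noindent\emph{Step 2: the lift.} Write $X_{ij}=n_{ij}U_{ij}$ with $\|U_{ij}\|_p=1$, $U_{ji}=U_{ij}^*$ and $U_{ii}\ge0$. If $U=\sum_mx_me_mf_m^*$ is a singular value decomposition with all $x_m>0$, write $g[U]=\sum_mg(x_m)e_mf_m^*$. Define a Hermitian block matrix $Z(s)$ by
\[
Z_{ij}(s)=g[U_{ij}]\quad\text{with}\quad g(x)=z_{ij}(s/x).
\]
By~\eqref{eq:var} and Step 1, it suffices to prove
\begin{equation}\label{eq:lift}
\int Q_s(X,Z(s))\,\dd\nu(s)\ \ge\ \int Q_s(N,z(s))\,\dd\nu(s).
\end{equation}
All integrals below converge, since $z(s)$ is bounded and is $O(1/s)$ at infinity.

The first two terms of $Q_s$ contribute equally to both sides. To see this, substitute $s=xu$ in
\[
\int x\,z_{ij}(s/x)\,\dd\nu(s)\qquad\text{and}\qquad\int s\,z_{ij}(s/x)^2\,\dd\nu(s).
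\]
Each is $x^p$ times its value at $x=1$, and the singular values of $U_{ij}$ satisfy $\sum_mx_m^p=1$.

The third term is $-\sum_{i,j,k}w_i^{-1}n_{jk}\tr Z_{ij}U_{jk}Z_{ki}$. So~\eqref{eq:lift} follows if, for all $i,j,k$,
\begin{equation}\label{eq:triple}
\operatorname{Re}\int\tr Z_{ij}U_{jk}Z_{ki}\,\dd\nu\ \le\ \int z_{ij}z_{ki}\,\dd\nu .
\end{equation}
If $i=j=k$, the same substitution gives equality.

\medskip\noindent\emph{Step 3: the case $j\ne i$ and $k\ne i$.} Consider the kernel
\[
G(x,y)=\int\beta(s/x)\beta(s/y)\,\dd\nu(s).
\]
With $\varphi(t)=\beta(e^t)e^{(p-1)t/2}$, it is a positive multiple of
\[
(xy)^{(p-1)/2}\int\varphi(t-\ln x)\varphi(t-\ln y)\,\dd t .
\]
By Plancherel's theorem there is a positive measure $\gamma$ on $\mathbb R$, of mass $G(1,1)$, with
\[
G(x,y)=\int g_u(x)\,g_{-u}(y)\,\dd\gamma(u),\qquad g_u(x)=x^{(p-1)/2+\mathrm iu}.
\]
The integral on the left of~\eqref{eq:triple} therefore equals
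\[
n_{ij}n_{ki}\int\tr g_u[U_{ij}]\,U_{jk}\,g_{-u}[U_{ki}]\,\dd\gamma(u).
\]
The three factors have norm one for the exponents $\frac{2p}{p-1}$, $p$ and $\frac{2p}{p-1}$. By H\"older's inequality the trace has modulus at most one. This gives the bound $n_{ij}n_{ki}G(1,1)$, which is the right side of~\eqref{eq:triple}.

\medskip\noindent\emph{Step 4: the case $j=i\ne k$.} Write $U_{ii}=\sum_ly_lv_lv_l^*$ and $U_{ik}=\sum_mx_me_mf_m^*$, keeping only nonzero singular values. Then
\[
\int\tr Z_{ii}U_{ik}Z_{ki}\,\dd\nu=n_{ik}\sum_{l,m}|v_l^*e_m|^2\,x_m^p\,\Lambda(y_l/x_m),
\]
where $\Lambda(\rho)=\int z_{ii}(s/\rho)\beta(s)\,\dd\nu(s)$. By~\eqref{eq:concave}, $\Lambda$ is concave and nondecreasing with $\Lambda(0+)=0$. Hence $\theta=\Lambda'(1)/p$ lies in $[0,\Lambda(1)]$, and
\[
\Lambda(\rho)\le\Lambda(1)+p\theta(\rho-1)\le\Lambda(1)+\theta(\rho^p-1).
\]
Thus $x^p\Lambda(y/x)\le(\Lambda(1)-\theta)x^p+\theta y^p$. The matrix $|v_l^*e_m|^2$ has row and column sums at most one, and $\sum x_m^p=\sum y_l^p=1$. So the double sum is at most $\Lambda(1)$, which proves~\eqref{eq:triple}. The remaining case $k=i\ne j$ follows by complex conjugation.
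\end{proof}

Differentiating at $p=2$ gives an entropy inequality.

\begin{lemma}\label{lem:entropy}
Let $X\ge0$, $N=N_2(X)$ and $0<b\le a$. With $f(x)=x^2\ln x^2$,
\[
\tr X^2(\ln X^2-\ln W^2)+\sum_{i,j}h(X_{ij})\ \le\ \E\,P_{a,b}[f](\xi_N).
\]
\end{lemma}

\begin{proof}
The function
\[
D(p)=\tr X^pW^{2-p}-\E\,P_{a,b}[x^p](\xi_{N_p(X)})
\]
is smooth near $p=2$ and nonnegative for $1<p<2$. It vanishes at $p=2$, because $P_{a,b}[x^2]=x^2$ and $\tr N^2=\tr X^2$. Hence $D'(2)\le0$. At $p=2$ we have
\[
\partial_pP_{a,b}[x^p]=\tfrac12P_{a,b}[f],\qquad\partial_p\|Y\|_p^2=-\tfrac12h(Y),
\]
and the claim is the inequality $2D'(2)\le0$.
\end{proof}

To use these lemmas we must bound the third moment of $\xi_N$. Put
\[
A=\sqrt{\frac{1-\delta}{\delta}},\qquad\mu=\E\,\xi_N=\tr NW,\qquad v=\operatorname{Var}\xi_N=\|N-\mu W\|_2^2 .
\]
Let $\eta_N$ take the values
\begin{equation}\label{eq:nodes}
a=\mu+A\sqrt v,\qquad b=\mu-\sqrt v/A
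\end{equation}
with probabilities $\delta$ and $1-\delta$. It has mean $\mu$, variance $v$ and third central moment $(A-A^{-1})v^{3/2}$. We have $b>0$ exactly when $\mu>\sqrt\delta\,\|N\|_2$. By~\eqref{eq:trace-HS}, this holds for $N=N_p(X)$ with $X>0$.

\begin{lemma}\label{lem:third}
Let $N$ be real and symmetric, and let $b$ be as in~\eqref{eq:nodes}.
\begin{enumerate}
\item[{\rm(a)}] Suppose that $b\ge0$, and that either $W=I/\sqrt d$ or $(A-1)\mu\le(A+1)\sqrt v$. Then $\E\,\xi_N^3\le\E\,\eta_N^3$.
\item[{\rm(b)}] If $(A-1)\mu>(A+1)\sqrt v$, then $\E(\xi_N-\mu)^3\le k\mu v$, where $k=(A-1)^2/A$.
\end{enumerate}
\end{lemma}

\begin{proof}
For real $x$ and $Y=N-xW$ we have $\E(\xi_N-x)^2=\|Y\|_2^2$ and $\E\,\xi_N(\xi_N-x)^2=\tr YNYW^{-1}$. It follows that
\begin{equation}\label{eq:third}
\E(\xi_N-x)^3=\tr Y^3W^{-1}+xJ(Y),\qquad J(Y)=\sum_{i,j}y_{ij}^2\frac{(w_i-w_j)^2}{2w_iw_j}.
\end{equation}

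(a) Take $x=b$. Then $\|Y\|_2^2=\delta(a-b)^2=v/(1-\delta)$. The inequality $(A-1)\mu\le(A+1)\sqrt v$ rearranges to $b(\sqrt{1-\delta}-\sqrt\delta)\le\|Y\|_2$. So either hypothesis gives $b|w_i-w_j|\le\|Y\|_2$ for all $i,j$. Since also $Y^3\le\|Y\|_2Y^2$, we obtain
\begin{align*}
\E(\xi_N-b)^3&\le\frac{\|Y\|_2}{2}\sum_{i,j}y_{ij}^2\Big(\frac1{w_i}+\frac1{w_j}+\Big|\frac1{w_i}-\frac1{w_j}\Big|\Big)\\
&\le\frac{\|Y\|_2^3}{\sqrt\delta}=\delta(a-b)^3=\E(\eta_N-b)^3 .
\end{align*}
The first two moments of $\xi_N$ and $\eta_N$ agree, so (a) follows.

(b) Here $A>1$. Let $Y=N-\mu W$ and $\mu_*=\frac{A+1}{A-1}\sqrt v<\mu$. Part (a) applies to the matrix $Y+\mu_*W$. By~\eqref{eq:third} it gives
\[
\tr Y^3W^{-1}+\mu_*J(Y)\le(A-A^{-1})v^{3/2}=k\mu_*v .
\]
Since $w_i/w_j\le A$ for all $i,j$, we also have $J(Y)\le kv$. Add $(\mu-\mu_*)$ times this inequality and use~\eqref{eq:third} with $x=\mu$.
\end{proof}

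For uniform weights the result takes a simple form. For $N=N_p(X)$, let $N^\flat$ be the matrix $\diag(a',b',\dots,b')$, with $a'\ge b'$, that has the same trace and the same $2$-norm as $N$. By~\eqref{eq:trace-HS}, $b'\ge0$.

\begin{lemma}\label{lem:flat}
For $X\ge0$ and $1\le p\le2$,
\[
\|X\|_p\ge\|N_p(X)^\flat\|_p\qquad\text{and}\qquad h(X)\ge h\big(N_2(X)^\flat\big)+\sum_{i,j}h(X_{ij}).
\]
\end{lemma}

\begin{proof}
By continuity we may assume that $X>0$ and $1<p<2$. Take $W=I/\sqrt d$ and the nodes~\eqref{eq:nodes} for $N=N_p(X)$. Then $\eta_N$ is $\sqrt d$ times a uniformly chosen diagonal entry of $N^\flat$. The cubic coefficient of $P_{a,b}[x^p]$ is negative, so Lemmas~\ref{lem:compress} and~\ref{lem:third}(a) give
\[
d^{p/2-1}\tr X^p\ge\E\,P_{a,b}[x^p](\eta_N)=\E\,\eta_N^p=d^{p/2-1}\tr(N^\flat)^p .
\]
The second inequality follows in the same way from Lemma~\ref{lem:entropy}, with $N=N_2(X)$. There the cubic coefficient is positive, and $\|N^\flat\|_2=\|X\|_2$.
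\end{proof}

\section{Proof of Theorem~\ref{thm:criterion}}

\subsection{Proof of (i)}

As a function of $Y^*Y$, the quantity $h(Y)$ is concave and homogeneous of degree one, hence superadditive. So~\eqref{eq:slices} gives $H_R(X)\le h\big((\tr_SX^2)^{1/2}\big)$, which proves the first implication. For the second, take $\cH_R=\mathbb C$.

\subsection{Proof of (ii)}

We follow the blockwise induction of \cite{King14,BDR}. It suffices to treat $k=1$. Let $\Psi_t$ act on $\bL(\cH_R)$, with invariant state $\omega$ and associated operator $\cK_R$. Apply $\mathrm{LS}(c)$ to $|Y|$ and $|Y^*|$ and use Lemma~\ref{lem:CS}. For every $Y\in\bL(\cH_R)$ this gives
\[
-h(Y)-\tfrac12\tr(Y^*Y+YY^*)\ln\omega\le c\,\la Y,\cK_RY\ra .
\]
Sum over the slices of $X\ge0$, use~\eqref{eq:slices}, and optimize over the frame:
\[
-H_R(X)-\tr X^2(I\ot\ln\omega)\le c\,\la X,(\id\ot\cK_R)X\ra .
\]
Adding~\eqref{eq:SLS} gives $\mathrm{LS}(c)$ for the product. Strong reversibility passes to products, so the last assertion follows from Theorem~\ref{thm:gross}.

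\section{Proof of Theorem~\ref{thm:gap}}

Since $\cK\ge\lambda\cK_\sigma$, we may assume that $\cK=\cK_\sigma$ and $\lambda=1$. Work in an eigenbasis of $\sigma$ and let $W=\sigma^{1/2}$. We prove~\eqref{eq:SLS} with the larger quantity $\sum_{i,j}h(X_{ij})$ in place of $H_R(X)$. By continuity and homogeneity we may then assume that $X>0$ and $\|X\|_2=1$.

Let $N=N_2(X)$, so that $\mu^2+v=1$. By the triangle inequality,
\[
\la X,(\cK_\sigma\ot\id)X\ra=1-\Big\|\sum_iw_iX_{ii}\Big\|_2^2\ge1-\mu^2=v .
\]
In view of Lemma~\ref{lem:entropy}, it is enough to find $0<b\le a$ such that $P=P_{a,b}[f]$ satisfies
\begin{equation}\label{eq:goal}
\E\,P(\xi_N)\le c(\delta)\,v .
\end{equation}
The cubic coefficient of $P$ is positive, because $f'''(x)=4/x$.

Suppose first that $(A-1)\mu\le(A+1)\sqrt v$, and take the nodes~\eqref{eq:nodes}. By Lemma~\ref{lem:third}(a),
\[
\E\,P(\xi_N)\le\E\,P(\eta_N)=\E\,\eta_N^2\ln\eta_N^2 .
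\]
The sharp two-point LS inequality \cite[Theorem A.2]{DSC} states that $\E\,\eta^2\ln\eta^2\le c(\delta)\operatorname{Var}\eta$ for every function $\eta$ with $\E\,\eta^2=1$ on a two-point space with weights $\delta$ and $1-\delta$. This proves~\eqref{eq:goal}.

Suppose now that $(A-1)\mu>(A+1)\sqrt v$. Take $b=\mu$ and $a=(1+k)\mu$, with $k$ as in Lemma~\ref{lem:third}(b). In Newton's form,
\[
P(x)=f(\mu)+f'(\mu)(x-\mu)+C_2(x-\mu)^2+C_3(x-\mu)^2(x-a),
\]
where $C_3>0$. Since $f''(x)=4\ln x+6$, Jensen's inequality gives
\[
C_2=\int_0^1(1-u)f''(\mu+uk\mu)\,\dd u\le\ln\mu^2+3+2\ln(1+k/3).
\]
By Lemma~\ref{lem:third}(b), the last term of $P(\xi_N)$ has nonpositive expectation. Using $\mu^2+v=1$ and $\ln\mu^2\le-v$, we get
\[
\E\,P(\xi_N)\le\ln\mu^2+v\big(3+2\ln(1+k/3)\big)\le2v\big(1+\ln(1+k/3)\big).
\]
Write $A=e^L$. Then $1+k/3=(2\cosh L+1)/3$ and $c(\delta)=2L\coth L$. So~\eqref{eq:goal} follows from Lemma~\ref{lem:hyp} in Appendix~\ref{app:hyp}, and the theorem is proved.

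\medskip
The first assertion of Corollary~\ref{cor:products}, and the implications (a)$\Rightarrow$(b)$\Rightarrow$(c), follow from Theorems~\ref{thm:criterion} and~\ref{thm:gap}. The implication (c)$\Rightarrow$(d) is trivial. Finally, (d)$\Rightarrow$(a) follows from Theorem~\ref{thm:gross} and the one-copy constant of \cite[Theorem 25]{BDR}.

\section{Proofs of Theorem~\ref{thm:norm} and Corollary~\ref{cor:cost}}

\subsection{Multiplicativity}

Product inputs give the inequality $\ge$. For the converse, recall that the $q\to p$ norm of a completely positive map is attained on positive semidefinite inputs \cite{Wat,Aud09}. It therefore suffices to bound $\tr Y(\Delta_r\ot\Psi)(X)$ for $X,Y\ge0$ with $\|X\|_q=\|Y\|_{p'}=1$, where $p'\le2$ is the conjugate exponent of $p$.

Let $M=N_q(X)$ and $N=N_{p'}(Y)$, and let $M^\circ,N^\circ$ be their traceless parts. By H\"older's inequality and then the Cauchy--Schwarz inequality,
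\begin{align*}
\tr Y(\Delta_r\ot\Psi)(X)&=r\sum_{i,j}\tr Y_{ji}\Psi(X_{ij})+\frac{1-r}{d}\sum_{i,j}\tr Y_{ii}\Psi(X_{jj})\\
&\le\|\Psi\|_{q\to p}\Big(r\tr MN+\frac{1-r}{d}\tr M\tr N\Big)\\
&\le\|\Psi\|_{q\to p}\Big(r\|M^\circ\|_2\|N^\circ\|_2+\frac1d\tr M\tr N\Big).
\end{align*}
The traceless parts of $M^\flat$ and $N^\flat$ are nonnegative multiples of the same matrix, and their norms are $\|M^\circ\|_2$ and $\|N^\circ\|_2$. Hence the last bracket equals
\[
\tr N^\flat\Delta_r(M^\flat)\le\|\Delta_r\|_{q\to p}\,\|M^\flat\|_q\,\|N^\flat\|_{p'} .
\]
By Lemma~\ref{lem:flat}, the last two norms are at most one. This proves Theorem~\ref{thm:norm}.

\subsection{Entanglement cost}

Let $\cE(Y)=\tr(Y)I/d$. A matrix $Y$ with $\|Y\|_2=1$ represents a bipartite pure state. Its entanglement entropy is $h(Y)$, and its overlap with the maximally entangled state is $\la Y,\cE Y\ra$.

The function $F\mapsto E_{\rm f}(\omega_F)$ is convex and continuous, and it vanishes on $[0,1/d]$. So it is the supremum of its affine minorants $\gamma F-e$ with $\gamma\ge0$. Fix such a minorant. We claim that for every $Y\in\bL((\mathbb C^d)^{\ot n})$,
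\begin{equation}\label{eq:cost}
h(Y)\ge\sum_{m=1}^n\big(\gamma\la Y,\cE_mY\ra-e\|Y\|_2^2\big),
\end{equation}
where $\cE_m$ is $\cE$ acting on the $m$th factor.

For $n=1$ this holds because twirling by local unitaries makes any state isotropic, preserves the overlap, and does not increase $E_{\rm f}$. For the induction step, Lemma~\ref{lem:CS} with $T=\sum_m\cE_m$ allows us to assume that $Y\ge0$. Form blocks with respect to the first factor and let $N=N_2(Y)$. By Lemma~\ref{lem:flat} and the case $n=1$,
\[
h(Y)-\sum_{i,j}h(Y_{ij})\ge h(N^\flat)\ge\frac\gamma d(\tr N)^2-e\|Y\|_2^2\ge\gamma\la Y,\cE_1Y\ra-e\|Y\|_2^2 .
\]
The last step uses $\la Y,\cE_1Y\ra=\|\sum_iY_{ii}\|_2^2/d$. Applying the induction hypothesis to each $Y_{ij}$ proves~\eqref{eq:cost}.

Averaging~\eqref{eq:cost} over a pure-state decomposition of $\omega_F^{\ot n}$ gives $E_{\rm f}(\omega_F^{\ot n})\ge n(\gamma F-e)$. Taking the supremum over minorants gives $E_{\rm f}(\omega_F^{\ot n})\ge nE_{\rm f}(\omega_F)$. Product decompositions give the reverse inequality.

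\section{Proof of Theorem~\ref{thm:counter}}

We perturb a depolarizing generator by a random walk on a free group. Testing two copies with a maximally entangled state is an idea of Hayden and Winter~\cite{HW} and Hastings~\cite{Has}. Haagerup's inequality was used in additivity problems by Collins~\cite{Col}.

\subsection{The semigroup}

Let $n$ be a large even integer and consider the free group on $n/2$ generators, with word length $|g|$. Let $g\mapsto U_g$ be the representation that sends the generators to independent Haar orthogonal $d\times d$ matrices. Define a self-adjoint completely positive map by
\[
T(Y)=n^{-1/2}\sum_{|g|=1}U_gYU_g^* .
\]

We use the strong asymptotic freeness theorem of Bordenave and Collins~\cite{BC}, in its orthogonal version. Almost surely, as $d\to\infty$, we have $d^{-1}\tr U_g\to0$ for $g\ne e$. Moreover, for finitely supported $(a_g)$, the norm of $\sum a_gU_g$, and the norm of $Y\mapsto\sum a_gU_gYU_g^*$ on traceless matrices, both converge to the norm of $\sum a_gg$ in the regular representation.

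This last norm is at most $(j+1)(\sum|a_g|^2)^{1/2}$ when $a$ is supported on words of length $j$, by Haagerup's inequality~\cite{Haag}. For the sum of the $n$ words of length one it equals $2\sqrt{n-1}$, by Kesten's theorem~\cite{Kes}. Pointwise convergence of seminorms on a finite-dimensional space is uniform on the unit sphere. So we may fix a realization for which, for all large $d$,
\begin{gather}
\|T(Y)\|_2\le2\|Y\|_2\quad\text{whenever }\tr Y=0,\label{eq:expander}\\
\sum_{|g|=j}|v^*U_gw|^2\le16\quad\text{for unit vectors $v,w$ and }j=1,2 .\notag
\end{gather}
By the spectral theorem, the second property implies that for Hermitian $B,C$,
\begin{equation}\label{eq:haag}
\Big|\sum_{|g|=j}\tr BU_gCU_g^*\Big|\le16\,\|B\|_1\|C\|_1,\qquad j=1,2 .
\end{equation}

Let $\theta=(\ln n)/20$ and $\kappa=(\ln n)/250$, and let $\cE(Y)=\tr(Y)I/d$ as before. For $d\ge n$ so large that the first coefficient is positive, put
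\[
\cL=(\ln d+\kappa-\theta\sqrt n)(\id-\cE)+\theta(\sqrt n\,\id-T).
\]
This generates a reversible semigroup with $\sigma=I/d$. As operators on $\bL(\mathbb C^d)$,
\begin{equation}\label{eq:Lbound}
\cL\le(\ln d+\kappa)\,\id-\theta T,\qquad\text{with equality on traceless matrices.}
\end{equation}

\subsection{One copy}

Let $X\ge0$ and $Y=X-\cE(X)$. Rothaus's lemma~\cite{Rot}, applied to the eigenvalues of $X$, states that $\Ent_\sigma(X)\le\Ent_\sigma(Y)+2\|Y\|_2^2$. Here $\Ent_\sigma(Y)=\|Y\|_2^2\ln d-h(Y)$, and $\la X,\cL X\ra=\la Y,\cL Y\ra$. By~\eqref{eq:Lbound}, $\mathrm{LS}(1)$ follows if
\begin{equation}\label{eq:onecopy}
\theta\la Y,TY\ra-h(Y)\le\kappa-2
\end{equation}
for every traceless Hermitian $Y$ with $\|Y\|_2=1$.

Order the eigenvalues of $Y$ so that $|y_1|\ge|y_2|\ge\cdots$. Split the spectral decomposition as $Y=Y_1+Y_2+Y_3$, according to the ranges
\[
m\le n^{0.1},\qquad n^{0.1}<m\le n^{0.8},\qquad m>n^{0.8}
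\]
of the index $m$, and let $x_j=\|Y_j\|_2$. Since $y_m^2\le1/m$,
\[
h(Y)\ge(0.1x_2^2+0.8x_3^2)\ln n .
\]

We have $\|Y_1\|_1\le n^{0.05}$ and $\|Y_2\|_1\le n^{0.4}$. Also $T^2(Y)=Y+n^{-1}\sum_{|g|=2}U_gYU_g^*$. So~\eqref{eq:haag} gives
\[
|\la Y_1,T(Y_1+2Y_2)\ra|\le48\,n^{-0.05},\qquad\|TY_1\|_2^2\le1+16\,n^{-0.9}.
\]
The matrix $Y'=Y_2+Y_3$ has trace $-\tr Y_1$. By~\eqref{eq:expander} and $T(I)=\sqrt n\,I$,
\[
\la Y',TY'\ra\le2(x_2^2+x_3^2)+n^{0.6}/d .
\]
Now
\[
\la Y,TY\ra=\la Y_1,T(Y_1+2Y_2)\ra+2\la TY_1,Y_3\ra+\la Y',TY'\ra .
\]
Hence $\la Y,TY\ra\le2x_3+2(x_2^2+x_3^2)+\epsilon_n$, where $\epsilon_n\to0$ depends only on $n$. It follows that
\[
\theta\la Y,TY\ra-h(Y)\le\Big(0.1x_3-0.7x_3^2+\frac{\epsilon_n}{20}\Big)\ln n\le\Big(\frac1{280}+\frac{\epsilon_n}{20}\Big)\ln n .
\]
For large $n$ this proves~\eqref{eq:onecopy}.

\subsection{Two copies}

Let $\Omega=d^{-1/2}\sum_ie_i\ot e_i$, and let $\Pi_g$ be the projection onto $(U_g\ot I)\Omega$. Put
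\[
Q=n^{-1/2}\sum_{|g|=1}\Pi_g,\qquad X=a\Pi_e+bQ,\qquad b=0.1,\quad a=\sqrt{1-b^2}.
\]
Since $U_g$ is real, $(I\ot U_g)\Omega=(U_{g^{-1}}\ot I)\Omega$. Therefore
\[
(T\ot\id)\Pi_e=(\id\ot T)\Pi_e=Q .
\]
Inner products of positive semidefinite matrices are nonnegative, and $\|Q\|_2\ge1$. So each of $\la X,(T\ot\id)X\ra$ and $\la X,(\id\ot T)X\ra$ is at least $2ab$. By~\eqref{eq:Lbound},
\[
\Ent_{\sigma\ot\sigma}(X)-\la X,(\cL\ot\id+\id\ot\cL)X\ra\ \ge\ 4\theta ab-2\kappa\|X\|_2^2-h(X).
\]

Keep $n$ fixed and let $d\to\infty$. The $n+1$ vectors $(U_g\ot I)\Omega$ with $|g|\le1$ become orthonormal. Thus $\|X\|_2\to1$, and $h(X)$ tends to a limit that is at most $b^2\ln n+\ln2$. The limit of the right side is therefore at least
\[
\Big(\frac{ab}{5}-\frac1{125}-b^2\Big)\ln n-\ln2\ \ge\ 0.0018\ln n-\ln2 .
\]
This is positive for large $n$. Choosing first $n$ and then $d$ large, we find that $\Phi_t$ satisfies $\mathrm{LS}(1)$ and $\Phi_t\ot\Phi_t$ does not. Theorem~\ref{thm:gross} gives the statements about $\mathrm{HC}(1)$.

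\appendix
\section{Proof of Lemma~\ref{lem:CS}}\label{app:CS}

By the polar decomposition, $Y=BC^*$ with $BB^*=|Y^*|$ and $CC^*=|Y|$. For each Kraus operator $V$ of $T$,
\[
2|\tr Y^*VYV^*|=2|\tr(B^*VB)(C^*VC)^*|\le\|B^*VB\|_2^2+\|C^*VC\|_2^2 .
\]
The right side equals $\tr|Y^*|V|Y^*|V^*+\tr|Y|V|Y|V^*$. Summing over $V$ gives the first inequality. For $T=e^{-t\cK}$ that inequality is an equality at $t=0$, and differentiating there gives the second.

\section{A hyperbolic inequality}\label{app:hyp}

The following is S\'andor's inequality for the identric mean~\cite{San}. We include a proof.

\begin{lemma}\label{lem:hyp}
For $L>0$ we have $1+\ln\frac{2\cosh L+1}{3}\le L\coth L$.
\end{lemma}

\begin{proof}
Let $g(L)$ be the right side minus the left side, so that $g(0+)=0$. Then
\begin{align*}
(2\cosh L+1)\sinh^2L\cdot g'(L)&=(\cosh L+2)\sinh L-(2\cosh L+1)L\\
&=\sum_{m\ge1}\frac{4^m-4m}{(2m+1)!}\,L^{2m+1}\ge0 .\qedhere
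\end{align*}
\end{proof}

\end{document}
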